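\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bZ{\mathbb Z}\def\bH{\mathbb H}
\def\cD{\mathcal D}\def\cS{\mathcal S}\def\cR{\mathcal R}\def\cH{\mathcal H}
\def\cW{\mathcal W}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\fg{\mathfrak g}\def\fz{\mathfrak z}\def\id{\mathrm I}
\def\db{\bar\partial_b}

\begin{document}

\title{Endpoint Sobolev embeddings on graded groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 43A80; Secondary: 46E35, 22E30, 35H10}
\keywords{Graded groups, Sobolev spaces, Rockland systems, cancelling operators}

\begin{abstract}
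We extend the Sobolev embedding theorem of Fischer and Ruzhansky on graded groups to $p=1$. For a Rockland system $A$, the critical estimate by $\|Au\|_1$ holds if and only if $A$ satisfies a cancellation condition in the representations of the group, and it then holds with Lorentz and Besov norms. For a small loss of derivatives the Rockland condition is necessary too. This answers a question of Van Schaftingen and Yung. We also determine when two positive Rockland operators define the same Sobolev spaces for $p=1$ and $p=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Fischer and Ruzhansky \cite{FR} attached Sobolev spaces $L^p_s(G)$ to a positive Rockland operator $\cR$, of degree $\nu$, on a graded group $G$, extending Folland's theory \cite{F} for stratified groups. For $1<p<\infty$ they proved that these spaces do not depend on $\cR$, and that $L^p_s\subset L^q_{s-a}$ when $p<q<\infty$ and $a=Q(\frac1p-\frac1q)$, where $Q$ is the homogeneous dimension. Both statements break down for $p=1$.

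On $\bR^n$ the embedding is recovered for $p=1$ by replacing the Laplacian with a suitable system. After the work of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite{VS} showed that the right systems are those which are elliptic and cancelling. Stolyarov obtained the Lorentz and Besov refinements in \cite{S1}, and treated $\bR^n$ with anisotropic dilations in \cite{S2}. In the non-abelian case, a duality estimate on stratified groups was proved in \cite{CVS}, and particular complexes were studied in \cite{Y,WY,BFP}. The most general result known to us is due to Van Schaftingen and Yung \cite{VSY}. It gives sufficient conditions on stratified groups, with a Lebesgue norm on the left-hand side, and their necessity is left there as an open question.

Here we characterise the endpoint embedding on every graded group. Let $A$ be a left-invariant system of differential operators, homogeneous of degree $m$. Our main result, Theorem \ref{thm_main}, concerns the inequality
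\begin{equation}\label{eq_main}
\|\cR^{\frac{m-a}\nu}u\|_{q}\le C\|Au\|_1,\qquad q=\frac Q{Q-a},
\end{equation}
for test functions $u$, where $0<a\le m$ and $a<Q$. If $A$ satisfies the Rockland condition, then \eqref{eq_main} holds exactly when $A$ is cancelling in the sense of Definition \ref{def_sys}, and $L^q$ may then be replaced by the Lorentz space $L^{q,1}$. If $a$ does not exceed the smallest weight of the dilations, then \eqref{eq_main} also forces the Rockland condition.

It follows that the first hypothesis of \cite{VSY} is necessary. The second one, the existence of a suitable differential operator annihilating $Au$, turns out not to be: on a non-abelian group the cancellation may be non-local. For the same reason, the $L^1$ inequality for $(0,r)$-forms on the Heisenberg group $\bH_d$ holds also for $r=1$ and $r=d-1$, the two degrees excluded in \cite{Y,WY}.

The analytic core is an extension of the theorems of \cite{S1,S2} to all homogeneous groups. The proofs in these papers rest on monotonicity formulae for Gaussian kernels, compactness and a combinatorial argument. We replace all three by one inequality between two scales, which also gives a short proof in the abelian case.

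Section \ref{sec_prel} contains the notation and the results that we quote. The estimate for measures is proved in Section \ref{sec_meas}, and the cancellation condition is analysed in Section \ref{sec_canc}. We combine them in Section \ref{sec_emb}. The last section is devoted to examples, to the comparison with \cite{VSY}, and to the dependence of $L^1_s$ on $\cR$.

\section{Preliminaries}\label{sec_prel}

In this section we fix our conventions, which mostly follow \cite{FR}, and define the systems to be studied.

\subsection{Graded and homogeneous groups}

Let $G\neq\{0\}$ be a graded group with Lie algebra $\fg=\oplus_j\fg_j$, identified with $\bR^n$ by exponential coordinates. The dilations $D_r$ act on a basis $X_1,\dots,X_n$ of left-invariant vector fields with weights $1\le\upsilon_1\le\dots\le\upsilon_n$. We set $Q=\sum\upsilon_j$ and $[\alpha]=\sum\upsilon_j\alpha_j$. By \cite{HS} there is a homogeneous norm with $|x^{-1}|=|x|$ and $|xy|\le|x|+|y|$. We fix one and write $B_r=\{|x|<r\}$. For $k\in\bZ$ we put
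$$
\phi_{[k]}=4^{kQ}\,\phi\circ D_{4^k}.
$$
Convolution is given by $f*K(x)=\int K(y^{-1}x)f(y)\,dy$, where $f$ may be vector-valued and $K$ matrix-valued. Thus $X^\alpha(f*K)=f*X^\alpha K$. The total variation of a measure is $\|\cdot\|_\cM$, and $q'$ is the exponent conjugate to $q$.

\subsection{Sobolev spaces}

We fix a positive Rockland operator $\cR$ of degree $\nu$. The following facts, in which $1<p<\infty$, are in \cite{FR} and \cite[Chapter 4]{FRb}.

For $s\ge0$ the operator $\cR^{s/\nu}$ is closed on $L^p$ and homogeneous of degree $s$. Its domain, with the graph norm, is $L^p_s$. On functions with all left-invariant derivatives in $L^1\cap L^\infty$ its action does not depend on $p$. For $0\le b<s$,
\begin{equation}\label{eq_moment}
\|\cR^{b/\nu}f\|_p\le C\|f\|_p^{1-b/s}\|\cR^{s/\nu}f\|_p^{b/s}.
\end{equation}
For $s\in\bR$ the space $L^p_s$ decreases with $s$, is reflexive with dual $L^{p'}_{-s}$, and $X^\alpha$ maps it continuously into $L^p_{s-[\alpha]}$. Finally, $\|f\|_{\tilde p}\le C\|\cR^{b/\nu}f\|_p$ for $f\in\cS(G)$ if $p<\tilde p<\infty$ and $b=Q(\frac1p-\frac1{\tilde p})$.

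The last inequality with $b$ small, H\"older's inequality and \eqref{eq_moment} give $\|u\|_{L^p_s}\le C\|\cR^{s/\nu}u\|_p$ for $u\in\cD(B_1)$ and $s\ge0$. By dilation,
\begin{equation}\label{eq_poinc}
\|X^\beta u\|_p\le CR^{s-[\beta]}\|\cR^{s/\nu}u\|_p,\qquad u\in\cD(B_R),\ [\beta]\le s.
\end{equation}

\subsection{Rockland systems}

Let $V,E$ be finite-dimensional Hermitian spaces. A \emph{system of degree} $m>0$ is a non-zero operator
$$
A=\sum_{[\alpha]=m}A_\alpha X^\alpha,\qquad A_\alpha\in\mathrm{Hom}(V,E).
$$
Its formal adjoint is $A^*$. Real systems are treated by complexification. Throughout, $\pi$ denotes a non-trivial irreducible unitary representation of $G$, with Hilbert space $\cH_\pi$ and smooth vectors $\cH_\pi^\infty$.

\begin{definition}\label{def_sys}
The system $A$ is \emph{Rockland} if $\pi(A)$ is injective on $\cH_\pi^\infty\otimes V$ for every $\pi$. It is \emph{cancelling} if $e=0$ is the only vector of $E$ such that
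\begin{equation}\label{eq_canc}
\cH_\pi\otimes e\subset\overline{\pi(A)(\cH_\pi^\infty\otimes V)}\qquad\text{for every }\pi.
\end{equation}
\end{definition}

For $G=\bR^n$ these are the ellipticity and the condition $\bigcap_{\xi\ne0}A(\xi)V=\{0\}$ of \cite{VS}. We shall use the Helffer--Nourrigat theorem \cite{HN} in its version for systems \cite[Theorem A]{DH}: \emph{every Rockland system is hypoelliptic}. If $A$ is Rockland, then so is $\Delta:=A^*A$.

\section{Invariant spaces of measures}\label{sec_meas}

In this section $G$ may be any homogeneous group, with real weights normalised by $\upsilon_1\ge1$, and $E$ is a finite-dimensional real Euclidean space.

\begin{theorem}\label{thm_meas}
Let $\cW$ be a weak-$*$ closed subspace of $\cS'(G;E)$, invariant under left translations and dilations. Assume that $e\delta_0\notin\cW$ for every $e\in E\setminus\{0\}$. Then for any $q\in(1,\infty]$ and $K\in\cS(G)$ there is $C>0$ such that every finite measure $f\in\cW$ satisfies
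\begin{equation}\label{eq_meas}
\sum_{k\in\bZ}4^{-kQ/q'}\|f*K_{[k]}\|_q\le C\|f\|_\cM.
\end{equation}
\end{theorem}

The assumption is necessary, since for $f=e\delta_0$ all the terms of the series are equal. For abelian $G$ the theorem is due to Stolyarov \cite{S1,S2}. We borrow two ideas from these papers and from their martingale model \cite{ASW}: the increments of the $L^1$-norms of successive averages of $f$ are summable, and where an increment is small $f$ has almost constant direction. We exploit this by testing $f$ against a truncated logarithm orthogonal to $\cW$. The averages will not be required to lie in $\cW$, which matters because right convolution does not preserve $\cW$.

\subsection{A sequence of averages}

Fix $\rho\in\cD(B_6)$ with $\rho\ge0$, $\int\rho=1$ and $\inf_{B_4}\rho>0$. For $i<j$ let
$$
\rho^{i,j}=\rho_{[j-1]}*\dots*\rho_{[i+1]}*\rho_{[i]}.
$$
Since $\rho^{0,j}$ is the convolution of a probability measure on $B_2$ with $\rho$, we have
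\begin{equation}\label{eq_rho}
\operatorname{supp}\rho^{i,j}\subset B_{8\cdot4^{-i}},\qquad \rho^{i,j}\le C4^{iQ},\qquad \rho^{0,j}\ge c>0\ \text{ on }B_2,
\end{equation}
with constants independent of $i,j$.

Let $\xi_0,\xi_1,\dots$ be independent random elements of $G$ with densities $\rho_{[0]},\rho_{[1]},\dots$. As $|\xi_j|\le6\cdot4^{-j}$, the products $\xi_j\cdots\xi_1\xi_0$ converge for the complete metric $|xy^{-1}|$. The law of the limit is the convolution of a compactly supported measure with $\rho$, so it has a density $\phi\in\cD(G)$. The limit of $\xi_j\cdots\xi_1$ then has density $\phi_{[1]}$, whence $\phi=\phi_{[1]}*\rho$.

Let $f$ be a finite $E$-valued measure and $q\in(1,\infty)$. The averages $f_k=f*\phi_{[k]}$ tend to $f$ in $\cS'$ as $k\to+\infty$, and $f_i=f_j*\rho^{i,j}$ for $i<j$. We set
$$
F_k=4^{-kQ/q'}\|f_k\|_q,\qquad \mu_k=\|f_k\|_1,\qquad \varepsilon_k=\sum_{j\ge1}4^{-j}(\mu_{k+j}-\mu_k).
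$$
The sequence $\mu_k$ is non-decreasing and bounded by $\|f\|_\cM$. Hence
\begin{equation}\label{eq_eps}
\sum_{k\in\bZ}\varepsilon_k\le\sum_{j\ge1}j4^{-j}\|f\|_\cM\le\|f\|_\cM,\qquad \sup_kF_k\le\|\phi\|_q\|f\|_\cM.
\end{equation}
Replacing $f$ by $f_{[l]}$ only shifts the indices of these three sequences, so we may work at the scale $k=0$. Define
$$
w(x)=(1+|x|)^{-Q-1},\qquad M_j=|f_j|*w,\qquad d_j=|f_j|*\rho^{0,j}-|f_0|,
$$
with $d_0=0$. Then $d_j\ge0$ and $\int d_j=\mu_j-\mu_0$. The weight $w$ is symmetric and lies in $L^1\cap L^\infty$. Moreover $w(xy)$ and $w(yx)$ are comparable with $w(x)$ for $|y|\le8$.

\begin{lemma}\label{lem_tail}
For all integers $j,N\ge0$, all $x\in G$ and $\Psi\in\cS(G;E)$,
\begin{gather}
\|M_j\|_q+\|M_j\|_\infty\le C(F_0+\mu_j-\mu_0),\label{eq_M}\\
\big|\langle f-f_N,\Psi(x^{-1}\cdot)\rangle\big|\le C_\Psi\sum_{j>N}4^{-j}M_j(x).\label{eq_tail}
\end{gather}
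Here $C$ depends only on $G$, $\rho$ and $q$, and $C_\Psi$ is a Schwartz seminorm of $\Psi$.
\end{lemma}

\begin{proof}
For $j\ge1$ we have $w\le C\rho^{0,j}*w$ by \eqref{eq_rho}. Thus $M_j\le C(|f_0|+d_j)*w$ for all $j\ge0$, and Young's inequality gives \eqref{eq_M}.

Next, $f-f_N=\sum_{j>N}(f_j-f_j*\rho_{[j-1]})$ in $\cS'$. The pairing of the $j$-th term with $\Psi(x^{-1}\cdot)$ is
$$
\iint f_j(xy)\cdot\big(\Psi(y)-\Psi(yz)\big)\,\rho_{[j-1]}(z)\,dz\,dy.
$$
Integrating along $t\mapsto y\exp(t\log z)$ and using $\upsilon_1\ge1$, we find $|\Psi(y)-\Psi(yz)|\le C_\Psi|z|w(y)$ for $|z|\le6$. As $|z|\le24\cdot4^{-j}$ in the integral, \eqref{eq_tail} follows.
\end{proof}

\subsection{An inequality between two scales}

\begin{proposition}\label{prop_step}
Let $\cW$ be as in Theorem \ref{thm_meas} and $q\in(1,\infty)$. There are an integer $L\ge2$ and a constant $C$ such that, for every finite measure $f\in\cW$ and every $k\in\bZ$,
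$$
F_{k+L}\le\tfrac12F_k+C\varepsilon_k.
$$
\end{proposition}

\begin{proof}
We may take $k=0$. The integers $N>L\ge2$ will be chosen at the end, and constants depend on them only when this is indicated.

Let $\cW^\perp\subset\cS(G;E)$ be the annihilator of $\cW$. If $e$ is orthogonal to $\psi(0)$ for all $\psi\in\cW^\perp$, then $e\delta_0\in\cW^{\perp\perp}=\cW$, so $e=0$. Hence there is a linear map $E\ni e\mapsto\psi_e\in\cW^\perp$ with $\psi_e(0)=e$. For a unit vector $e$ we put
$$
\Psi(y)=\sum_{i=0}^{L-1}\psi_e(D_{4^i}y),\qquad \lambda(y)=\#\{i:\ 0\le i<L,\ 4^i|y|<1\}.
$$
All left translates of $\Psi$ belong to $\cW^\perp$. We have $|\psi_e(y)-e|\le C|y|$ for $|y|<1$ and $|\psi_e(y)|\le C|y|^{-Q-1}$ for $|y|\ge1$. Summing two geometric series, we obtain
$$
|\Psi(y)-\lambda(y)e|\le Cw(y),\qquad y\in G,
$$
with $C$ independent of $e$ and $L$. Together with \eqref{eq_tail}, this gives for every $x\in G$
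$$
\int\lambda(y)\,e\cdot f_N(xy)\,dy\le CM_N(x)+C_L\sum_{j>N}4^{-j}M_j(x).
$$
Now $0\le\lambda\le L\mathbf 1_{B_1}$, and $\lambda\ge L-1\ge L/2$ on $B':=B_{8\cdot4^{-L}}$. Therefore
\begin{equation}\label{eq_local}
\frac12\int_{xB'}|f_N|\le\int_{xB_1}\big(|f_N|-e\cdot f_N\big)+\frac CLM_N(x)+C_L\sum_{j>N}4^{-j}M_j(x).
\end{equation}

We choose $e$ depending on $x$. Pick $x'\in xB_1$ at which $d_N$ does not exceed its mean over $xB_1$, so that $d_N(x')\le C\,d_N*w(x)$. Take a unit vector $e$ with $e\cdot f_0(x')=|f_0(x')|$. By \eqref{eq_rho},
$$
d_N(x')=\int\big(|f_N(z)|-e\cdot f_N(z)\big)\rho^{0,N}(z^{-1}x')\,dz\ge c\int_{xB_1}\big(|f_N|-e\cdot f_N\big).
$$
Since $f_L=f_N*\rho^{L,N}$, we deduce from \eqref{eq_rho} and \eqref{eq_local} that
$$
|f_L|\le C4^{LQ}\eta,\qquad\text{where}\quad \eta=d_N*w+\frac1LM_N+C_L\sum_{j>N}4^{-j}M_j.
$$

The function $\eta$ is a sum of convolutions of non-negative functions with $w$. So $\eta(xy)$ is comparable with $\eta(x)$ for $|y|\le1$, with constants depending only on $Q$, and $\eta^{q-1}\le C\,\eta^{q-1}*w$. By the symmetry of $w$ and H\"older's inequality,
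$$
F_L^q=4^{-LQ(q-1)}\int|f_L|^q\le C\int\eta^{q-1}|f_L|\le C\int\eta^{q-1}M_L\le C\|\eta\|_q^{q-1}\|M_L\|_q.
$$
We fix $N=N(L)>L$ with $C_L4^{-N}\le1/L$. We have $\|d_N*w\|_q\le C(\mu_N-\mu_0)$ and $\mu_j-\mu_0\le4^j\varepsilon_0$. So \eqref{eq_M} yields, for some $C'_L$,
$$
\|\eta\|_q\le\frac CL(F_0+C'_L\varepsilon_0),\qquad \|M_L\|_q\le C(F_0+C'_L\varepsilon_0).
$$
Consequently $F_L\le CL^{-1/q'}(F_0+C'_L\varepsilon_0)$ with $C$ independent of $L$. It remains to take $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_meas}]
Let $q<\infty$. We sum Proposition \ref{prop_step} over $|k|\le J$ and use \eqref{eq_eps}:
$$
\sum_{|k|\le J}F_k\le L\sup_kF_k+\sum_{|k|\le J}F_{k+L}\le\frac12\sum_{|k|\le J}F_k+C\|f\|_\cM.
$$
Hence $\sum_kF_k\le C\|f\|_\cM$. Applying \eqref{eq_tail} with $N=0$ to $\Psi(y)=K(y^{-1})e$, for $e$ in a basis of $E$, we get $|f*K|\le C\sum_{j\ge0}4^{-j}M_j$. By \eqref{eq_M} and dilation,
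$$
4^{-kQ/q'}\|f*K_{[k]}\|_q+4^{-kQ}\|f*K_{[k]}\|_\infty\le C(F_k+\varepsilon_k).
$$
Summing over $k$ proves \eqref{eq_meas} both for $q$ and for $\infty$.
\end{proof}

\section{Cancelling Rockland systems}\label{sec_canc}

From now on $G$ is graded. In this section $A$ is a Rockland system of degree $m$, and we relate Definition \ref{def_sys} to the hypothesis of Theorem \ref{thm_meas}.

\subsection{A reproducing formula}

The next lemma follows the first steps of Folland's construction of fundamental solutions \cite[Theorem 2.1]{F}.

\begin{lemma}\label{lem_kappa}
There are $\zeta,\kappa\in\cD(G;\mathrm{End}\,V)$ with $\int\zeta=\id$ and $\Delta\kappa=\zeta_{[1]}-\zeta$.
\end{lemma}

\begin{proof}
Consider the continuous functions $u$ supported in $\bar B_1$ such that $\Delta u$ is smooth. They form a Fr\'echet space for the norms $\|u\|_\infty+\|\Delta u\|_{C^N}$, and they are smooth by hypoellipticity. The closed graph theorem gives $\|u\|_{C^1}\le C(\|u\|_\infty+\|\Delta u\|_{C^N})$ for some $N$. For $u\in\cD(B_r;V)$ with $r$ small, the term $\|u\|_\infty$ can be absorbed, so $|u(0)|\le C\|\Delta u\|_{C^N}$.

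As $\Delta^*=\Delta$, the Hahn--Banach theorem provides a distribution $P$ with $\Delta P=\delta_0\id$ on $B_r$. It is smooth on $B_r\setminus\{0\}$. After a cut-off, $P$ has compact support and $\Delta P=\delta_0\id-\zeta$ with $\zeta\in\cD$. Pairing with constants shows that $\int\zeta=\id$. The distribution $\kappa=P-4^{-2m}P_{[1]}$ satisfies $\Delta\kappa=\zeta_{[1]}-\zeta$, so it is smooth.
\end{proof}

For a matrix-valued function we write $K^\dagger(x)=K(x^{-1})^*$. Let $K=(A\kappa)^\dagger\in\cD(G;\mathrm{Hom}(E,V))$. Integration by parts gives $u*(\Delta\kappa)^\dagger=(Au)*K$. After dilation, every $u\in\cD'(G;V)$ satisfies
\begin{equation}\label{eq_repr}
u*\zeta^\dagger_{[j+1]}-u*\zeta^\dagger_{[j]}=4^{-mj}(Au)*K_{[j]},\qquad j\in\bZ.
\end{equation}

Let $\cS_0$ denote the space of Schwartz functions orthogonal to all polynomials. The following is a standard property of homogeneous kernels (compare \cite{CGGP}).

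\begin{lemma}\label{lem_S}
There is a continuous linear map $S:\cS_0(G;V)\to\cS(G;V)$ such that $\Delta Sh=h$ for all $h\in\cS_0(G;V)$.
\end{lemma}

\begin{proof}
We set $Sh=\sum_{j\in\bZ}4^{-2mj}h*\kappa_{[j]}$. The maps $h\mapsto h*\kappa_{[j]}$, $j\ge0$, are equicontinuous on $\cS$. For $j<0$ and $r=4^j$,
$$
X^\alpha(h*\kappa_{[j]})(x)=r^{Q+[\alpha]}\int(X^\alpha\kappa)\big((D_ry)^{-1}D_rx\big)h(y)\,dy.
$$
As $h\in\cS_0$, we may subtract from $z\mapsto(X^\alpha\kappa)(z^{-1}D_rx)$ its Euclidean Taylor polynomial of degree $N-1$ at $0$. The group law being polynomial, for any $M$ the remainder at $z=D_ry$ is at most
$$
Cr^N(1+|y|)^{N'}(1+r|x|)^{-M}\le Cr^{N-M}(1+|y|)^{N'}(1+|x|)^{-M},
$$
with $N'$ depending on $N,M,\alpha$. Taking $N>M+2m$, we see that the series converges in $\cS$ and that $S$ is continuous. Finally, $\Delta Sh=\lim_{J\to\infty}(h*\zeta_{[J]}-h*\zeta_{[-J]})=h$.
\end{proof}

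\subsection{Equivalent forms of the cancellation condition}

\begin{proposition}\label{prop_canc}
For $e\in E$ the following are equivalent:
\begin{itemize}
\item[(a)] $e$ satisfies \eqref{eq_canc};
\item[(b)] $(e,\psi(0))=0$ for every $\psi\in\cS(G;E)$ with $A^*\psi=0$;
\item[(c)] $AU=e\delta_0-\Phi$ for some compactly supported distribution $U$ and some $\Phi\in\cD(G;E)$.
\end{itemize}
Thus $A$ is cancelling if and only if the values at $0$ of the Schwartz solutions of $A^*\psi=0$ span $E$.
\end{proposition}

\begin{proof}
Assume (a), and let $\psi$ be a Schwartz solution. For $v\in\cH_\pi^\infty\otimes V$ and $v'\in\cH_\pi$, the $V$-valued function $W(x)=\langle\pi(x)v,v'\rangle$ has bounded left-invariant derivatives. Hence
$$
0=\int(AW,\psi)=\int\big(\langle\pi(x)\pi(A)v,v'\rangle,\psi(x)\big)\,dx.
$$
By \eqref{eq_canc} and continuity we may replace $\pi(A)v$ with $v''\otimes e$, for any $v''\in\cH_\pi$. So the Fourier transform of $x\mapsto(e,\psi(x))$ vanishes at every $\pi$. By Plancherel's theorem this function is zero, which gives (b).

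Assume (b). If $g\in\cS_0(G;E)$, then $A^*g\in\cS_0$, and $g-ASA^*g$ is a Schwartz solution. Thus $(e,g(0))=(e,ASA^*g(0))$. The functional $h\mapsto(e,ASh(0))$ is continuous on $\cS_0$, so it extends to a tempered distribution $U$. Then $AU-e\delta_0$ vanishes on $\cS_0$, that is, it is a polynomial. By hypoellipticity $U$ is smooth away from $0$, and a cut-off gives (c).

Assume (c). For $v\in\cH_\pi^\infty$ write $\widehat Uv=\int\pi(x)^{-1}v\otimes U(x)\,dx$. This vector lies in $\cH_\pi^\infty\otimes V$, and $\pi(A)\widehat Uv=\widehat{AU}v$. Therefore
$$
4^{-mj}\pi(A)\widehat{U_{[j]}}v=v\otimes e-\widehat{\Phi_{[j]}}v.
$$
It suffices to show that the uniformly bounded operators $\widehat{\Phi_{[j]}}$ tend strongly to $0$ as $j\to-\infty$. For $y\in G$ we have
$$
\big\|\widehat{\Phi_{[j]}}(\pi(y)-\id)\big\|\le\|\Phi((D_{4^j}y)\,\cdot)-\Phi\|_1\longrightarrow0.
$$
The ranges of the operators $\pi(y)-\id$ span a dense subspace, because $\pi$ has no non-zero invariant vector. This proves (a).
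\end{proof}

\section{The Sobolev embedding theorem for $p=1$}\label{sec_emb}

We can now state and prove the main result.

\begin{theorem}\label{thm_main}
Let $A$ be a system of degree $m$ on a graded group $G$. Let $0<a\le m$ with $a<Q$, and set $q=Q/(Q-a)$ and $s=m-a$.
\begin{itemize}
\item[(i)] Suppose that $A$ is Rockland and cancelling. If $u\in L^1(G;V)$ and $Au$ is a finite measure, then $u\in L^q_s$ and
$$
\|\cR^{s/\nu}u\|_{L^{q,1}}\le C\|Au\|_\cM,
$$
with $C$ independent of $u$. In particular \eqref{eq_main} holds.
\item[(ii)] If $A$ is Rockland and \eqref{eq_main} holds on $\cD(G;V)$, then $A$ is cancelling.
\item[(iii)] If $a\le\upsilon_1$ and \eqref{eq_main} holds on $\cD(G;V)$, then $A$ is Rockland.
\end{itemize}
Hence, for $a\le\upsilon_1$, Inequality \eqref{eq_main} holds if and only if $A$ is Rockland and cancelling.
\end{theorem}

Some restriction on $a$ is needed in Part (iii). On $\bR^4$, for instance, Fubini's theorem gives $\|u\|_2^2\le\|\partial_1\partial_2u\|_1\|\partial_3\partial_4u\|_1$, although $(\partial_1\partial_2,\partial_3\partial_4)$ is not elliptic.

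\subsection{Sufficiency}

\begin{proof}[Proof of Part (i) of Theorem \ref{thm_main}]
We regard $E$ as a real space and let $\cW\subset\cS'(G;E)$ be the annihilator of the Schwartz solutions of $A^*\psi=0$. This space is closed, is invariant under left translations and dilations, and contains $f=Au$. By Proposition \ref{prop_canc} it contains no $e\delta_0$ with $e\ne0$.

Let $v_j=4^{-mj}f*K_{[j]}$ be the functions in \eqref{eq_repr}. Theorem \ref{thm_meas}, applied to the entries of $X^\alpha K$, gives for every $\alpha$ and $p\in(1,\infty]$
\begin{equation}\label{eq_blocks}
\sum_{j\in\bZ}4^{j(m-[\alpha]-Q/p')}\|X^\alpha v_j\|_p\le C\|f\|_\cM.
\end{equation}
Fix an integer $N>s/\nu$. For $1<p<\infty$, Inequality \eqref{eq_moment} implies
$$
4^{-js}\|\cR^{s/\nu}v_j\|_p\le C\big(\|v_j\|_p+4^{-jN\nu}\|\cR^Nv_j\|_p\big),
$$
and therefore $\sum_j4^{j(a-Q/p')}\|\cR^{s/\nu}v_j\|_p\le C\|f\|_\cM$. We use this for $p=q_0,q_1$, where $1<q_0<q<q_1<\infty$ and $\frac1q=\frac{1-\theta}{q_0}+\frac\theta{q_1}$. Since $a=Q/q'$ and $\|g\|_{L^{q,1}}\le C\|g\|_{q_0}^{1-\theta}\|g\|_{q_1}^\theta$, H\"older's inequality for sums yields
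$$
\sum_j\|\cR^{s/\nu}v_j\|_{L^{q,1}}\le C\|f\|_\cM.
$$

As $J\to\infty$, we have $u*\zeta^\dagger_{[J]}\to u$ in $L^1$ and $u*\zeta^\dagger_{[-J]}\to0$ in $L^q$. Moreover $\sum_{j\ge0}\|v_j\|_q<\infty$ by \eqref{eq_blocks}. So \eqref{eq_repr} shows that $u=\sum_jv_j$ in $L^q$. We conclude because $\cR^{s/\nu}$ is closed on $L^q$ and $L^{q,1}$ is normable and complete.
\end{proof}

The same decomposition gives Hardy, $L^\infty$ and Besov estimates.

\begin{corollary}\label{cor_more}
Let $A$ be Rockland and cancelling, and let $a,q,s$ be as in Theorem \ref{thm_main}. For $u\in\cD(G;V)$, each of the following is at most $C\|Au\|_1$:
\begin{itemize}
\item[(i)] $\|X^\alpha u\|_{L^{q,1}}$ and $\big\||x|^{-a}X^\alpha u\big\|_1$, if $[\alpha]=s$;
\item[(ii)] $\|X^\alpha u\|_\infty$, if $[\alpha]=m-Q$;
\item[(iii)] $\int_0^\infty t^{N-s/\nu}\|\cR^Ne^{-t\cR}u\|_q\,\frac{dt}t$, if $N$ is an integer and $0<s<N\nu$.
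\end{itemize}
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{eq_blocks} with $p=q_0,q_1$ as above, and from $|x|^{-a}\in L^{q',\infty}$. Part (ii) is \eqref{eq_blocks} with $p=\infty$. The heat kernel of $\cR$ is Schwartz, so
$$
\|\cR^Ne^{-t\cR}v_j\|_q\le C\min\big(\|\cR^Nv_j\|_q,\ t^{-N}\|v_j\|_q\big).
$$
For each $j$ we split the integral in (iii) at $t=4^{-j\nu}$, and then sum using \eqref{eq_blocks}.
\end{proof}

\subsection{Necessity}

For Part (ii) we regularise a fundamental solution, as is done on $\bR^n$ in \cite{VS}.

\begin{proof}[Proof of Part (ii) of Theorem \ref{thm_main}]
Suppose that $e\ne0$ satisfies \eqref{eq_canc}, and take $U$ and $\Phi$ from Proposition \ref{prop_canc} (c). With $\phi$ as in Section \ref{sec_meas}, the functions $u_j=\phi_{[j]}*U$, $j\ge0$, are smooth and supported in a fixed ball. The sequence $Au_j=\phi_{[j]}e-\phi_{[j]}*\Phi$ is bounded in $L^1$. By \eqref{eq_main} and \eqref{eq_poinc}, $u_j$ is bounded in $L^q_s$, so $Au_j$ is bounded in $L^q_{-a}$. Letting $j\to\infty$, we see that $g\mapsto g(0)$ extends from $\cD(G)$ to a bounded functional on $L^{q'}_a$.

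Take $g\in\cD(G)$ with $g(0)=1$. Since $aq'=Q$, the functions $g\circ D_r$, $r\ge1$, are bounded in $L^{q'}_a$. They tend to $0$ in $L^{q'}$ as $r\to\infty$, hence weakly in the reflexive space $L^{q'}_a$. But they all equal $1$ at the origin, a contradiction.
\end{proof}

Part (iii) requires solutions of $AW=0$ which are concentrated on thin sets. The choice of $Y$ in the proof below is the one familiar from Kirillov's lemma.

\begin{lemma}\label{lem_W}
If $A$ is not Rockland, there is a non-zero smooth solution $W$ of $AW=0$ with the following properties. All the functions $X^\beta W$ are bounded, and for large $R$ there are sets $\Omega_R\subset B_R$ such that
$$
|\Omega_R|\le CR^{Q-1/2},\qquad \sup_{B_R\setminus\Omega_R}|X^\beta W|\le C_{\beta,N}R^{-N}\quad\text{for all }\beta,N.
$$
\end{lemma}

\begin{proof}
Let $0\neq v\in\cH_\pi^\infty\otimes V$ satisfy $\pi(A)v=0$.

First let $\pi(x)=e^{i\ell(x)}$ be a character, with $\ell\ne0$ linear. Take $b\in\cD((1,2))$ with $\int b=1$, and set
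$$
W(x)=\Big(\int b(\lambda)e^{i\ell(D_\lambda x)}d\lambda\Big)v.
$$
Then $W(0)=v$ and $AW=0$, and each $X^\beta W$ has the same form with another amplitude. Write $\ell(D_\lambda x)=\sum_{j\le d}\lambda^j\ell_j(x)$, where $\ell_j$ is the component of $\ell$ on $\fg_j$ and $\ell_d\ne0$. The set $\Omega_R=\{x\in B_R:|\ell_d(x)|\le R^{d-1/2}\}$ has the required measure. On $B_R\setminus\Omega_R$ the phase equals $\ell_d(x)(\lambda^d+O(R^{-1/2}))$, where the error is a polynomial in $\lambda$ with coefficients $O(R^{-1/2})$. Repeated integration by parts in $\lambda$ gives the decay.

Now let $\dim\cH_\pi>1$, and take $W(x)=\langle\pi(x)v,v'\rangle$ with $v'\in\cH_\pi^\infty$ such that $W(0)\neq0$. Then $AW=0$. The vectors of $\fg$ on which $\pi$ is scalar form a proper ideal $\fz$. As $\fg/\fz$ is nilpotent, there is $Y\notin\fz$ with $[\fg,Y]\subset\fz$. Thus $\pi([X,Y])=i\ell(X)$ for a real linear form $\ell$. Since $\pi$ vanishes on $[\fg,\fz]$,
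$$
\pi(x)\pi(Y)\pi(x)^{-1}=\pi(Y)+i\ell(x),\qquad x\in G.
$$
By Schur's lemma and $Y\notin\fz$, we have $\ell\ne0$. For any smooth vectors $v_1,v_2$,
$$
i\ell(x)\langle\pi(x)v_1,v_2\rangle=\langle\pi(x)\pi(Y)v_1,v_2\rangle+\langle\pi(x)v_1,\pi(Y)v_2\rangle.
$$
Iterating this identity gives $|X^\beta W(x)|\le C_{\beta,N}(1+|\ell(x)|)^{-N}$. We may therefore take $\Omega_R=\{x\in B_R:|\ell(x)|\le R^{1/2}\}$.
\end{proof}

\begin{proof}[Proof of Part (iii) of Theorem \ref{thm_main}]
Suppose that $A$ is not Rockland, and let $W$ be given by Lemma \ref{lem_W}. Fix $\chi\in\cD(B_1)$ equal to $1$ on $B_{1/2}$, and set
$$
u_R=(\chi\circ D_{1/R})W,\qquad \cN(R)=\|\cR^{s/\nu}u_R\|_q.
$$
By \eqref{eq_moment}, $\cN(R)=O(R^{Q/q})$ as $R\to\infty$. Since $AW=0$, every term in the Leibniz expansion of $Au_R$ contains a derivative of the cut-off. Only derivatives $X^\beta W$ with $[\beta]\le m-\upsilon_1\le s$ occur, and \eqref{eq_main} gives
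$$
\cN(R)\le C\sum_{[\beta]\le s}R^{[\beta]-m}\|X^\beta W\|_{L^1(B_R)}.
$$
On $B_R$ we have $W=u_{2R}$. So H\"older's inequality on $\Omega_R$ and \eqref{eq_poinc} imply
$$
\|X^\beta W\|_{L^1(B_R)}\le CR^{(Q-1/2)/q'}R^{s-[\beta]}\cN(2R)+C_NR^{-N}.
$$
As $Q/q'+s=m$, we obtain
$$
\cN(R)\le CR^{-1/(2q')}\cN(2R)+C_NR^{-N}\qquad\text{for every }N.
$$
Starting from the polynomial bound and iterating, we find that $\cN(R)$ decays faster than any power of $R$. By \eqref{eq_poinc}, $\|W\|_{L^q(B_{R/2})}\le CR^s\cN(R)\to0$. Hence $W=0$, a contradiction.
\end{proof}

\section{Further properties and comparisons}

In this section we give examples and relate our results to earlier ones. We use the fact that the enveloping algebra of $\fg$, real or complex, is a left and right Ore domain and so has a division ring of fractions \cite[Section 3.6]{D}.

\subsection{Systems acting on scalar functions}

A positive Rockland operator is injective on $\cS(G)$, so it is not cancelling, and \eqref{eq_main} fails for $A=\cR$. Two independent operators, however, are always enough.

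\begin{corollary}\label{cor_scalar}
Let $V=\bC$. A Rockland system $A=(A_1,\dots,A_k)$ whose components span a space of dimension at least two is cancelling. In particular, if $n\ge2$ and $m$ is a common multiple of the weights, then
$$
\|\cR^{\frac{m-a}\nu}u\|_{L^{Q/(Q-a),1}}\le C\sum_{j=1}^n\|X_j^{m/\upsilon_j}u\|_1,\qquad 0<a\le m,\ a<Q,
$$
for all $u\in L^1(G)$ for which the right-hand side is finite.
\end{corollary}

\begin{proof}
Suppose that some $e\ne0$ satisfies Proposition \ref{prop_canc} (c). After a change of basis of $E$, the distributions $A_1U-\delta_0$ and $A_2U$ are smooth, and $A_2\ne0$. By the Ore condition, $L_1A_1=L_2A_2$ for some left-invariant operators with $L_1\ne0$. Then $L_1\delta_0$ is smooth, which is impossible.

The system $(X_j^{m/\upsilon_j})_j$ is Rockland. Indeed, by skew-symmetry a smooth vector annihilated by a power of each $\pi(X_j)$ is annihilated by each $\pi(X_j)$, so it is invariant and hence zero.
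\end{proof}

For such $m$ and $n\ge2$, Goodman's space $\{u:X^\alpha u\in L^1\text{ for }[\alpha]\le m\}$, see \cite{G}, therefore embeds into $L^{Q/(Q-a)}_{m-a}$.

\subsection{Comparison with the results on stratified groups}

On $\bH_d=\bC^d\times\bR$, where $Q=2d+2$, let $Z_j=\partial_{z_j}+i\bar z_j\partial_t$ and $\db=\sum_jd\bar z_j\wedge\bar Z_j$.

\begin{corollary}\label{cor_CR}
Let $d\ge2$ and $1\le r\le d-1$. Every smooth compactly supported $(0,r)$-form $u$ on $\bH_d$ satisfies
$$
\|u\|_{L^{Q/(Q-1),1}}\le C\big(\|\db u\|_1+\|\db^*u\|_1\big).
$$
\end{corollary}

Inequalities of this kind, with the norm of $L^{Q/(Q-1)}$, were proved in \cite{Y,WY} for $r\ne1,d-1$. The Euclidean analogue for the exterior derivative is false for $1$-forms \cite{LS}.

\begin{proof}
Let $A=(\db,\db^*)$. That $A$ is Rockland is classical, and we recall the argument. We have $Z_j^*=-\bar Z_j$ and $[Z_j,\bar Z_k]=-2i\delta_{jk}\partial_t$. For $v=\sum_Jv_J\,d\bar z^J$ and $\pi(\partial_t)=i\lambda$, it follows that
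\begin{gather*}
\|\pi(A)v\|^2=\sum_J\Big(\sum_{j\in J}\|\pi(Z_j)v_J\|^2+\sum_{j\notin J}\|\pi(\bar Z_j)v_J\|^2\Big),\\
\|\pi(Z_j)v_J\|^2-\|\pi(\bar Z_j)v_J\|^2=2\lambda\|v_J\|^2.
\end{gather*}
Each $J$ is non-empty and has non-empty complement. So $\pi(A)v=0$ forces $\lambda\|v_J\|^2=0$, then $\pi(Z_j)v_J=\pi(\bar Z_j)v_J=0$ for all $j$, and finally $v=0$.

By Proposition \ref{prop_canc}, $A$ is cancelling if we can prescribe the value at $0$ of a Schwartz $(0,r-1)$-form $\psi''$ with $\db\psi''=0$, and of a Schwartz $(0,r+1)$-form $\psi'$ with $\db^*\psi'=0$. For $r\ge2$ we take $\psi''=\db\chi$, and for $r\le d-2$ we take $\psi'=\db^*\chi$. Here $\chi$ is a test form whose coefficients are linear in $z,\bar z$ near $0$. For the remaining cases let $b\in\cD((1,2))$ with $\int b=1$, and
$$
g(z,t)=\int b(\lambda)e^{i\lambda t-\lambda|z|^2}d\lambda.
$$
This function is Schwartz, with $g(0)=1$ and $\bar Z_jg=0$ for all $j$. We take $\psi''=g$ if $r=1$, and $\psi'=\bar g\,d\bar z_1\wedge\dots\wedge d\bar z_d$ if $r=d-1$. Theorem \ref{thm_main} with $a=m=1$ concludes the proof.
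\end{proof}

Now let $G$ be stratified with $Q\ge2$, let $A$ be a real system of degree $m$, and let $\nabla$ be the horizontal gradient. Van Schaftingen and Yung \cite{VSY} prove
\begin{equation}\label{eq_VSY}
\|\nabla^{m-1}u\|_{Q/(Q-1)}\le C\|Au\|_1,\qquad u\in\cD(G;V),
\end{equation}
under two hypotheses. The first is the estimate $\|\nabla^mu\|_2\le C\|Au\|_2$, which they show to be equivalent to the hypoellipticity of $A^*A$. The second is the existence of a homogeneous left-invariant differential operator $L$ with $LA=0$ whose symmetrisation is cocancelling; in particular $L\ne0$. They ask whether \eqref{eq_VSY} implies these hypotheses.

\begin{corollary}
Inequality \eqref{eq_VSY} holds if and only if $A$ is Rockland and cancelling. It implies the first hypothesis of \cite{VSY}, but not the second.
\end{corollary}

\begin{proof}
Here $\upsilon_1=1$, and $\|\nabla^{m-1}u\|_q$ is equivalent to $\|\cR^{(m-1)/\nu}u\|_q$ for $1<q<\infty$ \cite{F,FRb}. So the equivalence is Theorem \ref{thm_main} with $a=1$. If $A$ is Rockland, then $A^*A$ is hypoelliptic.

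For the last assertion, take $A=(\db,\db^*)$ on the $(0,1)$-forms of $\bH_2$. It satisfies \eqref{eq_VSY} by Corollary \ref{cor_CR}. We view it as a $4\times4$ matrix over the real enveloping algebra. If $Ap=0$ for a column $p$ with entries in this algebra, then $A(p\chi)=0$ for every $\chi\in\cD(G)$. By \eqref{eq_VSY} we get $p\chi=0$, so $p=0$. Clearing denominators on the right, we see that the square matrix $A$ is injective, hence invertible, over the division ring of fractions. Thus $LA=0$ implies $L=0$.
\end{proof}

\subsection{Dependence on the Rockland operator}

We finish with the endpoint cases of the independence theorem of \cite{FR}. As in that paper, $p=\infty_o$ refers to the space $C_o(G)$ of continuous functions vanishing at infinity. For $p\in\{1,\infty_o\}$ and $s>0$, it is shown in \cite{FR,FRb} that $L^p_{s,\cR}$ is the domain of $\cR_p^{s/\nu}$, that the graph norm is an equivalent norm, that $\cS(G)$ is dense, and that the powers of $\cR$ and $\id+\cR$ act on $\cS(G)$ independently of $p$.

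\begin{theorem}
Let $\cR$ and $\cR'$ be positive Rockland operators of degrees $\nu$ and $\nu'$, let $s>0$ and $p\in\{1,\infty_o\}$. Then $L^p_{s,\cR}\subset L^p_{s,\cR'}$ if and only if $(\cR')^{\nu}=c\,\cR^{\nu'}$ for some $c>0$. In that case the two spaces are equal.
\end{theorem}

\begin{proof}
If the relation holds, then $(\cR')^{s/\nu'}$ is a positive multiple of $\cR^{s/\nu}$ on $\cS(G)$, and the spaces coincide.

Conversely, assume the inclusion. By the closed graph theorem, the left-invariant operator $(\cR')^{s/\nu'}(\id+\cR)^{-s/\nu}$ is bounded on $L^1$ or on $C_o$. By Wendel's theorem \cite{W}, or the Riesz representation theorem, it is the right convolution with a finite measure $\sigma$. Applying this to $(\id+\cR)^{s/\nu}(f\circ D_{1/r})$, with $f\in\cS(G)$, we get
$$
(\cR')^{s/\nu'}f=\big((r^\nu\id+\cR)^{s/\nu}f\big)*\sigma^r,
$$
where $\sigma^r$ is the image of $\sigma$ under $D_{1/r}$.

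Let $r\to0$. By the spectral theorem, $(r^\nu\id+\cR)^{s/\nu}f\to\cR^{s/\nu}f$ in $L^2$. The coefficients of the regular representation lie in $C_o(G)$. Hence the uniformly bounded operators $h\mapsto h*\sigma^r$ converge to $\sigma(\{0\})\id$ in the weak operator topology of $L^2$. So $(\cR')^{s/\nu'}=\sigma(\{0\})\cR^{s/\nu}$ on $\cS(G)$, which is a core for both of these self-adjoint operators. They are positive and injective, so $\sigma(\{0\})>0$. Raising them to the power $\nu\nu'/s$ gives the result.
\end{proof}

\end{document}
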